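\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vF}{\mathbf F}
\newcommand{\vq}{\mathbf q}
\newcommand{\vp}{\boldsymbol\varphi}
\newcommand{\bS}{\mathbb S}
\newcommand{\bL}{\mathbb L}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\Ov}{\overline}
\DeclareMathOperator{\Div}{div}
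\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Navier--Stokes--Fourier equations with slowly growing viscosity]{Stochastic Navier--Stokes--Fourier equations with constant or slowly growing viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct weak martingale solutions of the Navier--Stokes--Fourier system for a monatomic gas with radiation, driven by multiplicative noise in a bounded three-dimensional domain. The shear viscosity may be any continuous function of the temperature that is comparable to a positive concave function. This covers $\mu\approx(1+\vt)^\alpha$ for all $0\le\alpha\le1$, whereas existence was known for $\alpha=1$ with noise and for $\frac25<\alpha\le 1$ without noise. The solutions satisfy the entropy inequality and the total energy equality. The noise coefficients need only be continuous, and the data need not have finite moments. The main tool is a Morrey estimate for the density, valid up to the boundary.
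\end{abstract}

\maketitle

\section{Introduction}

The existence theory for viscous compressible fluids with large data goes back to Lions \cite{Li}. It was extended to heat-conducting fluids in \cite{Fe} and \cite{FN}. The formulation in \cite{FN} rests on the entropy inequality and the total energy balance, and it has the weak--strong uniqueness property \cite{FN2}. For randomly forced fluids, martingale solutions were constructed by Breit and Hofmanov\'a \cite{BH} in the barotropic case, by Smith and Trivisa \cite{ST} in the framework of \cite{Fe}, and by Breit and Feireisl \cite{BF} in the framework of \cite{FN}.

We consider the problem of \cite{BF}. The density $\vr$, the temperature $\vt$ and the velocity $\vu$ of a gas in a bounded domain $Q\subset\R^3$ obey
\begin{subequations}\label{sys}
\begin{align}
\mathrm d\vr+\Div(\vr\vu)\dt&=0,\\
\mathrm d(\vr\vu)+[\Div(\vr\vu\otimes\vu)+\nabla p]\dt&=\Div\bS\dt+\vr\vF(x,\vr,\vt,\vu)\dd W,\\
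\mathrm d(\vr e)+[\Div(\vr e\vu)+\Div\vq]\dt&=[\bS:\nabla\vu-p\Div\vu+\vr H]\dt,
\end{align}
\end{subequations}
with $\vu=0$ and $\vq\cdot\mathbf n=0$ on $\partial Q$. Here $W$ is a cylindrical Wiener process, $H$ is a heat source, and
\[
\bS=\mu(\vt)\mathbb D\vu+\eta(\vt)\Div\vu\,\mathbb I,\qquad
\mathbb D\vu=\nabla\vu+\nabla\vu^T-\tfrac23\Div\vu\,\mathbb I,\qquad
\vq=-\kappa(\vt)\nabla\vt .
\]
The pressure behaves like $\vr^{5/3}+\vr\vt+\vt^4$, and $\kappa$ like $1+\vt^3$. Gradients are controlled only through the entropy production rate
\[
\sigma=\frac1\vt\Big(\frac{\mu(\vt)}2|\mathbb D\vu|^2+\eta(\vt)|\Div\vu|^2+\frac{\kappa(\vt)}\vt|\nabla\vt|^2\Big).
\]

Because of the factor $1/\vt$, the theory requires the viscosity to grow with the temperature. Suppose $\mu\approx(1+\vt)^\alpha$. At a fixed time the energy and entropy bounds give $\vr\vu\in L^{5/4}$ and $\vu\in L^{18/(4-\alpha)}$. They place $\vr\vu\otimes\vu$ in a space better than $L^1$ exactly when $\alpha>\frac25$. This is the restriction in the deterministic theorem \cite[Theorem 3.1]{FN}. The stochastic theorem \cite[Theorem 2.1]{BF} assumes $\alpha=1$, and the range $\frac25<\alpha\le1$ is proposed as an extension in \cite[Section 7]{BF}. Bounded viscosities have been treated for other equations of state, see \cite{Fe,FNS}, and the range $0\le\alpha\le1$ has been treated for steady flows \cite{KPPS}.

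Our main result, Theorem \ref{main}, gives martingale solutions for all $0\le\alpha\le1$ and, more generally, whenever $\mu$ is comparable to a positive concave function. In particular, the viscosity coefficients may be constant. To our knowledge the case $\alpha\le\frac25$ is new even for $\vF=0$. We also dispense with three other hypotheses of \cite{BF}: differentiability of the transport coefficients, Lipschitz continuity of $\vF$, and the moment conditions on the data.

The task is to exclude concentration of kinetic energy. For $\alpha=0$ the velocity lies in $W^{1,9/5}$, so it suffices that balls of radius $r$ carry mass $O(r^\beta)$ with $\beta>\frac43$. The energy gives only $\beta=\frac65$. We prove that, on average in time,
\[
\sup_{x}\int_{B(x,r)}\vr\lesssim r^{27/20}.
\]
The estimate holds up to the boundary, which allows us to keep the equality sign in the energy balance.

The mechanism behind this bound is Serre's compensated integrability \cite{Se}, which controls $\vr^{1/3}p$ for inviscid gases by means of optimal transport. Two recent preprints apply related ideas to the deterministic barotropic Navier--Stokes system: Hong, Peng and Zhu \cite{HPZ} reach adiabatic exponents $\gamma>\frac43$ on the torus, and Liu and Zhang \cite{LZ} reach $\gamma>\frac98$ on $\R^3$. The closest to our argument is \cite{HPZ}. There the momentum equation is tested with a transport map, and optimality gives a sign to the inertial terms. Our proof rests on the same principle but uses a different map. We send the mass to lattice sites of limited capacity, with an entropic regularization of the kind described in \cite{PC}. This problem is finite-dimensional and its solution is adapted. The displacement is large only on a small set, so it can be cut off at the wall and paired with a stress that lies merely in $L^1_tL^{3/2}_x$.

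Section \ref{sec:frame} contains the hypotheses and the main theorem. In Section \ref{sec:approx} we take the solutions of \cite{BF} as approximations and derive energy bounds. The Morrey estimate is proved in Section \ref{sec:morrey} and applied to the pressure in Section \ref{sec:press}. In Section \ref{sec:limit} we show tightness in strong topologies and pass to the limit.

\section{Mathematical framework and the main result}\label{sec:frame}

We fix $T>0$ and write $Q_T=(0,T)\times Q$, $L^q_tX_x=L^q(0,T;X(Q))$ and $d(x)=\dist(x,\R^3\setminus Q)$. When needed, functions on $Q$ are extended by zero.

\subsection{Structural and constitutive assumptions}
The thermodynamic functions are those of \cite{BF,FN}. With $a>0$ and $Z=\vr/\vt^{3/2}$,
\begin{equation}\label{eos}
p=\vt^{5/2}P(Z)+\tfrac a3\vt^4,\qquad
\vr e=\tfrac32\vt^{5/2}P(Z)+a\vt^4,\qquad
\vr s=\vr S(Z)+\tfrac{4a}3\vt^3 .
\end{equation}
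Here $P\in C^1[0,\infty)\cap C^2(0,\infty)$, $P(0)=0$, $P'>0$ on $[0,\infty)$, and
\begin{equation}\label{P}
0<\tfrac53P(Z)-ZP'(Z)\le cZ,\qquad
\lim_{Z\to\infty}\frac{P(Z)}{Z^{5/3}}>0,\qquad
S'(Z)=-\frac32\,\frac{\frac53P(Z)-ZP'(Z)}{Z^2}.
\end{equation}
It follows that $P(Z)\approx Z+Z^{5/3}$, $P'(Z)\ge c^{-1}Z^{2/3}$ and $-c/Z\le S'(Z)<0$. Hence
\begin{gather}
p\approx\vr e\approx\vr^{5/3}+\vr\vt+\vt^4,\qquad
p(\xi,\vt)-p(\xi',\vt)\ge c^{-1}(\xi-\xi')^{5/3}\quad(\xi\ge\xi'),\label{pprop}\\
|\vr s|\le c\vt^3+c\vr(1+|\log\vr|+|\log\vt|),\qquad
\vr s\le\vr S(A)+cA\vt^{3/2}+c\vt^3\quad(A\ge1).\label{sprop}
\end{gather}

The coefficients $\mu,\eta,\kappa$ are continuous on $[0,\infty)$. We assume that there are a concave function $g$ with $1\le g(\vt)\le1+\vt$ and a constant $c_0$ such that
\begin{equation}\label{visc}
c_0^{-1}g\le\mu\le c_0g,\qquad
0\le\eta\le c_0(1+\vt),\qquad
c_0^{-1}(1+\vt^3)\le\kappa\le c_0(1+\vt^3).
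\end{equation}
The model case is $g=(1+\vt)^\alpha$ with $0\le\alpha\le1$.

\subsection{Noise and random data}
Let $W=(W_k)_{k\ge1}$ be a sequence of independent Wiener processes. Its paths are continuous in $\mathfrak U_0=\{(w_k):\sum_k w_k^2/k^2<\infty\}$. We put $\vF\dd W=\sum_k\vF_k\dd W_k$, where
\begin{equation}\label{noise}
\vF_k\in C(\Ov Q\times[0,\infty)^2\times\R^3;\R^3),\qquad
|\vF_k|\le f_k(1+|\vu|+\vr^{1/3}+\vt^{1/2}),\qquad
\sum_kf_k^2<\infty .
\end{equation}
In terms of the energy density $\mathcal E=\frac12\vr|\vu|^2+\vr e$ this gives
\begin{equation}\label{noise2}
\vr|\vF_k|^2\le cf_k^2(1+\mathcal E),\qquad
\vr|\vF_k|(1+|\vu|)\le cf_k(1+\mathcal E).
\end{equation}

A \emph{datum} is an element $(\vr_0,\vt_0,\vu_0,H)$ of $L^1(Q)\times L^1(Q)\times L^1(Q;\R^3)\times C(\Ov{Q_T})$. Write $s_0=s(\vr_0,\vt_0)$. The datum is \emph{admissible} if
\[
\vr_0\ge0,\quad\int_Q\vr_0\dx>0,\quad\vt_0>0,\quad H\ge0,\quad
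E_0:=\int_Q\mathcal E(\vr_0,\vt_0,\vu_0)\dx<\infty,\quad\vr_0s_0\in L^1(Q).
\]

\subsection{Martingale solutions}

\begin{definition}\label{def}
Let $\Lambda$ be a Borel probability measure concentrated on admissible data. A \emph{martingale solution} of \eqref{sys} with law of data $\Lambda$ consists of a stochastic basis $(\Omega,\mathfrak F,(\mathfrak F_t),\mathbb P)$ with a complete right-continuous filtration, an $(\mathfrak F_t)$-Wiener process $W$, a random datum and random fields $\vr,\vt,\vu$ with the following properties, (b)--(f) holding almost surely.
\begin{enumerate}
\item The datum is $\mathfrak F_0$-measurable and has law $\Lambda$. The restriction of $(\vr,\vt,\vu)$ to $(0,t)\times Q$ is $\mathfrak F_t$-measurable for every $t$.
\item We have $\vr\ge0$, $\vt>0$, $\mathcal E\in L^\infty_tL^1_x$, $\sigma\in L^1(Q_T)$, and
\begin{gather*}
\vr\in C_w([0,T];L^{5/3}(Q)),\qquad\vr\vu\in C_w([0,T];L^{5/4}(Q)),\\
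\vt\in L^2(0,T;W^{1,2}(Q)),\qquad\vu\in L^2(0,T;W^{1,8/5}_0(Q)).
\end{gather*}
All integrands below are integrable.
\item For $b(\vr)=\vr$, and for every $b\in C^1[0,\infty)$ that is constant for large arguments,
\begin{equation}\label{cont}
\int_{Q_T}\big[b(\vr)(\partial_t\psi+\vu\cdot\nabla\psi)+(b(\vr)-\vr b'(\vr))\psi\Div\vu\big]=-\int_Qb(\vr_0)\psi(0)
\end{equation}
for all $\psi\in C_c^\infty([0,T)\times\R^3)$.
\item For all $\vp\in C_c^\infty(Q;\R^3)$ and $\tau\in[0,T]$,
\begin{equation}\label{mom}
\int_Q(\vr\vu(\tau)-\vr_0\vu_0)\cdot\vp=\int_0^\tau\!\!\int_Q(\vr\vu\otimes\vu+p\mathbb I-\bS):\nabla\vp+\sum_k\int_0^\tau\!\Big(\int_Q\vr\vF_k\cdot\vp\Big)\mathrm dW_k .
\end{equation}
\item For all nonnegative $\psi\in C_c^\infty([0,T)\times\R^3)$,
\begin{equation}\label{ent}
\int_{Q_T}\Big[\vr s\,\partial_t\psi+\Big(\vr s\vu+\frac\vq\vt\Big)\cdot\nabla\psi+\Big(\sigma+\frac{\vr H}\vt\Big)\psi\Big]\le-\int_Q\vr_0s_0\psi(0).
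\end{equation}
\item For a.a.\ $\tau\in(0,T)$ the total energy $E=\int_Q\mathcal E\dx$ satisfies
\begin{equation}\label{en}
E(\tau)=E_0+\int_0^\tau\!\!\int_Q\Big(\vr H+\frac12\sum_k\vr|\vF_k|^2\Big)+\sum_k\int_0^\tau\!\Big(\int_Q\vr\vF_k\cdot\vu\Big)\mathrm dW_k .
\end{equation}
\end{enumerate}
\end{definition}

By (a) the fields have progressively measurable representatives, and these are used in the stochastic integrals.

\begin{theorem}\label{main}
Let $Q\subset\R^3$ be a bounded domain of class $C^{2+\iota}$, $\iota>0$. Assume \eqref{eos}, \eqref{P}, \eqref{visc} and \eqref{noise}. Then for every Borel probability measure $\Lambda$ concentrated on admissible data there is a martingale solution of \eqref{sys} in the sense of Definition \ref{def}.
\end{theorem}

\begin{remark}
If $g=(1+\vt)^\alpha$, then $\vu\in L^2_tW^{1,8/(5-\alpha)}_x$ by \eqref{korn} below. Suppose also that $H$ has a deterministic bound and that $E_0$ and $\int_Q\vr_0s_0$ have all moments. Then \eqref{Ebound}, \eqref{sigma} and \eqref{korn} give all moments of this norm of $\vu$, of $\esssup E$ and of $\|\vt\|_{L^2_tW^{1,2}_x}$. Thus for $\alpha=1$ we recover the solution class of \cite{BF}.
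\end{remark}

\begin{remark}
If $\vF=0$ and $\Lambda$ is a Dirac mass, almost every path is a weak solution of the deterministic system.
\end{remark}

\section{The approximate problem}\label{sec:approx}

\subsection{Approximate solutions}\label{ss:approx}
We use the following case of \cite[Theorem 2.1]{BF}.

\begin{theorem}[Breit--Feireisl]\label{BFthm}
In addition to the hypotheses of Theorem \ref{main}, suppose that $g=1+\vt$, that $\mu,\eta,\kappa\in C^1[0,\infty)$ with $\mu',\eta'$ bounded, that the $\vF_k$ are smooth and compactly supported with only finitely many nonzero, and that $\Lambda$ is a Dirac mass. Then there is a martingale solution with $\vu\in L^2(0,T;W^{1,2}_0(Q))$ a.s.
\end{theorem}

The definition in \cite{BF} lists \eqref{cont} only for $b(\vr)=\vr$. However, the last approximations in that paper satisfy the renormalized equation \cite[Section 6.3]{BF}. Their densities and initial densities converge in $L^1$, and their velocities converge weakly in $L^2_tW^{1,2}_x$ \cite[Sections 6.4, 6.5]{BF}. So the limit satisfies (c). By taking a weighted disjoint union of stochastic bases, we extend Theorem \ref{BFthm} to finitely supported $\Lambda$.

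Put $g_n=(1-\frac1n)g+\frac1n(1+\vt)$. This function is concave, and $\max\{1,\frac1n(1+\vt)\}\le g_n\le1+\vt$. Choose $C^1$ functions $\mu_n,\eta_n,\kappa_n$ that converge locally uniformly to $\mu,\eta,\kappa$ and satisfy \eqref{visc} with $g_n$ and a constant independent of $n$. To do so, smooth $\mu+\frac1n(1+\vt)$, $\eta$, $\kappa$ on $[0,n+1]$ and join them by a partition of unity to $\int_\vt^{\vt+1}g_n$, $0$, $1+\vt^3$ on $[n,\infty)$. Then $\mu_n'$ and $\eta_n'$ are bounded. Next, choose smooth compactly supported $\vF^n_k$, zero for $k>n$, that satisfy \eqref{noise} with $2f_k$ and converge locally uniformly to $\vF_k$.

For an admissible datum let $K_0$ be the least integer $A\ge1$ such that
\begin{equation}\label{K0}
E_0+\|H\|_\infty\le A,\qquad\int_Q\vr_0s_0\ge S(A)\int_Q\vr_0+\frac1A .
\end{equation}
It exists because $\vt_0>0$ and $S$ decreases, and \eqref{K0} holds for all $A\ge K_0$. The \emph{extended datum}
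\[
\mathbf d=(\vr_0,\vt_0,\vu_0,\vr_0\vu_0,\vr_0s_0,H,E_0,K_0)\in\mathcal X_0:=L^1(Q;\R^9)\times C(\Ov{Q_T})\times\R^2
\]
is a Borel function of the datum. A random variable in a separable metric space is a pointwise limit of random variables that take finitely many values, all in its range. Hence there are finitely supported laws $\Lambda_n$ on admissible data such that the law of $\mathbf d$ under $\Lambda_n$ converges weakly to its law under $\Lambda$.

The $n$-th \emph{approximate solution} is the one given by Theorem \ref{BFthm} for $\mu_n,\eta_n,\kappa_n,\vF^n,\Lambda_n$.

\subsection{Uniform energy bounds}
Consider any martingale solution, and set
\[
K=K_0+\esssup_{(0,T)}E,\qquad\E_L[X]=\E[\mathbf 1_{\{K\le L\}}X],\qquad\lambda=\tfrac43\mu(\vt)+\eta(\vt).
\]
From now on, constants $c$ depend only on $Q$, $T$, the functions in \eqref{eos}, $c_0$ and $\sum f_k^2$. Constants implied by $\lesssim$ may also depend on $L$. In particular, all constants are uniform along the approximate solutions.

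\begin{lemma}\label{bounds}
There is a random variable $\Xi$ with $\E\,\Xi^q\le c(q)$ for all $q\ge1$ such that
\begin{equation}\label{Ebound}
1+\esssup E\le(1+E_0)e^{c(1+\|H\|_\infty)}\,\Xi .
\end{equation}
On the event $\{K\le L\}$,
\begin{gather}
\|\vr\|_{L^\infty_tL^{5/3}_x}+\|\sqrt\vr\vu\|_{L^\infty_tL^2_x}+\|\vr\vu\|_{L^\infty_tL^{5/4}_x}+\|\vt\|_{L^\infty_tL^4_x}+\|p\|_{L^\infty_tL^1_x}\lesssim1,\label{b1}\\
\|\sigma\|_{L^1(Q_T)}+\|\log\vt\|_{L^2_tW^{1,2}_x}+\|\vt\|_{L^2_tW^{1,2}_x}+\|\vt\|_{L^3_tL^9_x}+\|\vt\|_{L^{17/3}(Q_T)}\lesssim1,\label{b2}\\
\|\vu\|_{L^2_tW^{1,8/5}_x}+\|\vu\|_{L^{3/2}_tW^{1,9/5}_x}+\|\sqrt\lambda\Div\vu\|_{L^{17/10}(Q_T)}\lesssim1,\label{b3}\\
\|\bS\|_{L^2_tL^{4/3}_x}+\|\bS\|_{L^1_tL^{3/2}_x}+\|(\vr s,\vr s\vu,\vq/\vt)\|_{L^{36/35}(Q_T)}\lesssim1.\label{b4}
\end{gather}
\end{lemma}

\begin{proof}
We identify $E$ with the continuous right-hand side of \eqref{en}. By It\^o's formula and \eqref{noise2}, the drift of $\log(1+E)$ is at most $c(1+\|H\|_\infty)$, and its martingale part $\mathcal M$ has quadratic variation at most $c$. This gives \eqref{Ebound} with $\Xi=\exp(\sup_t\mathcal M_t)$. The bounds \eqref{b1} follow from \eqref{pprop}.

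\emph{Temperature.} By \eqref{ent}, $\int_Q\vr s(\tau)\ge\int_Q\vr_0s_0+\int_0^\tau\int_Q\sigma$ for a.a.\ $\tau$. With \eqref{sprop} for $A=1$ we get
\begin{equation}\label{sigma}
\|\sigma\|_{L^1(Q_T)}\le c(1+\esssup E)-\int_Q\vr_0s_0 .
\end{equation}
On $\{K\le L\}$ this bounds $\nabla\log\vt$, $\nabla\vt$ and $\nabla\vt^{3/2}$ in $L^2(Q_T)$. Sobolev's inequality bounds $\vt$ in $L^3_tL^9_x$, and $\int_Q\vt^{17/3}\le\|\vt\|_9^3\|\vt\|_4^{8/3}$. Conservation of mass, together with \eqref{sprop} and \eqref{K0} for $A=L$, gives $\int_Q(L\vt^{3/2}+\vt^3)\ge1/(cL)$ at a.a.\ times. Since $\|\vt\|_4\lesssim1$, there is $\delta=\delta(L)>0$ with $|\{\delta\le\vt(t)\le1/\delta\}|\ge\delta$. Poincar\'e's inequality now bounds $\log\vt$, and \eqref{b2} follows.

\emph{Velocity.} Fix $t$ and let $\Theta=1+(\mathsf M\vt^2)^{1/2}\ge\vt$, where $\mathsf M$ is the Hardy--Littlewood maximal operator. By the Coifman--Rochberg theorem \cite{CR}, $\Theta$ is an $A_1$ weight with an absolute constant. That is, its mean over any ball $B$ is at most $c\Theta_B$, where $\Theta_B$ is its essential infimum on $B$. Both $g$ and $h(z)=z/g(z)$ are nondecreasing, since $g$ is positive and concave. Thus
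\[
h(\Theta_B)\le h(\Theta)\le h(\Theta_B)\,\Theta/\Theta_B\quad\text{on }B.
\]
Consequently $h(\Theta)\in A_1$ and $1/h(\Theta)\in A_2$, with absolute constants.

The operator $\Div\mathbb D=\Delta+\frac13\nabla\Div$ is elliptic. So $\nabla\vu$ is obtained from $\mathbb D\vu$ by a Fourier multiplier that is homogeneous of degree zero and smooth away from the origin. Such operators are bounded on $L^2$ with an $A_2$ weight, with norm controlled by the $A_2$ constant \cite{CF}. Therefore
\begin{equation}\label{korn}
\int_Q\frac{g(\Theta)}\Theta|\nabla\vu|^2\le c\int_Q\frac{g(\Theta)}\Theta|\mathbb D\vu|^2\le c\int_Q\frac{g(\vt)}\vt|\mathbb D\vu|^2\le c\int_Q\sigma .
\end{equation}
It follows that $\Theta^{-1/2}(|\nabla\vu|+\sqrt\lambda|\Div\vu|)$ is bounded in $L^2(Q_T)$. By the maximal theorem, $\Theta$ is bounded in $L^\infty_tL^4_x$, $L^3_tL^9_x$ and $L^{17/3}(Q_T)$. H\"older's inequality gives the three bounds in \eqref{b3}.

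\emph{Fluxes.} We have
\begin{equation}\label{Spt}
|\bS|\le c(1+\vt)\sqrt\sigma,\qquad|\vq/\vt|\le c(1+\vt^{3/2})\sqrt\sigma ,
\end{equation}
and $\vt$ is bounded in $L^\infty_tL^4_x\cap L^2_tL^6_x$. This settles $\bS$ and $\vq/\vt$. For the entropy terms we use \eqref{sprop}. The worst products are $\vt^3|\vu|$, with factors in $L^\infty_tL^{4/3}_x$ and $L^{3/2}_tL^{9/2}_x$, and $\vr|\vu||\log\vt|$, with factors in $L^\infty_tL^{5/4}_x$ and $L^2_tL^6_x$.
\end{proof}

\subsection{Random test functions}
For a bounded progressively measurable field $\vp$ put
\[
\mathcal I(\vp)=\sum_k\int_0^T\Big(\int_Q\vr\vF_k\cdot\vp\Big)\mathrm dW_k .
\]
Stopping when $K_0+E$ exceeds $L$ changes nothing on $\{K\le L\}$. Before that time $\|\vr\vF_k\|_1\lesssim f_k$. So It\^o's isometry gives
\begin{equation}\label{ito}
\E_L|\mathcal I(\vp)|\lesssim\|\vp\|_{L^\infty(\Omega\times Q_T)} .
\end{equation}
By the Burkholder--Davis--Gundy inequality, the increments of the stopped integral $\int\vr\vF\dd W$ in $W^{-2,2}(Q)$ have eighth moments $\lesssim|t-t'|^4$. The flux in \eqref{mom} is bounded in $L^2_tL^1_x$. Kolmogorov's criterion therefore yields
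\begin{equation}\label{holder}
\E_L\|\vr\vu\|_{C^{1/4}([0,T];W^{-3,2}(Q))}\lesssim1 .
\end{equation}

\begin{lemma}\label{test}
Let $\vp$ be an adapted random field that vanishes outside a fixed compact subset of $Q$. Assume that one of the following holds a.s.:
\begin{enumerate}
\item $\vp$ is Lipschitz in $(t,x)$;
\item $\vu\in L^2_tW^{1,2}_x$, $\vp$ and $\Div\vp$ are bounded, $\nabla\vp\in L^\infty_tL^{30}_x$ and $\partial_t\vp\in L^2_tL^6_x$.
\end{enumerate}
Then, a.s.,
\begin{equation}\label{testid}
\int_{Q_T}(p\Div\vp-\bS:\nabla\vp)+\int_{Q_T}\vr\vu\cdot(\partial_t\vp+\vu\cdot\nabla\vp)=\Big[\int_Q\vr\vu\cdot\vp\Big]_0^T-\mathcal I(\vp).
\end{equation}
\end{lemma}

\begin{proof}
Mollify $\vr\vu$ and $\vp$ in space. At each relevant point $x$, the first is a continuous semimartingale by \eqref{mom}, and the second is adapted and absolutely continuous in time. The product rule and the stochastic Fubini theorem give \eqref{testid} with $\vp$ replaced by its double mollification.

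We now remove the mollification. In case (a) all first derivatives converge boundedly and a.e. In case (b) the divergence does, which handles the pressure. The other deterministic terms converge because $\vr\vu\in L^\infty_tL^{5/4}_x$, $\vr\vu\otimes\vu\in L^2_tL^{30/29}_x$ and $\bS\in L^2_tL^{4/3}_x$. The stochastic integrands converge in $L^2(0,T;\ell^2)$ a.s., so the integrals converge in probability.
\end{proof}

\section{A Morrey estimate for the density}\label{sec:morrey}

Fix a smooth radial probability density $\omega$, supported in the unit ball and positive for $|x|\le\frac34$. Write $\omega_\ep=\ep^{-3}\omega(\cdot/\ep)$ and $f^\ep=\omega_\ep*f$. Let
\[
M(t,r)=\sup_{x\in\R^3}\int_{B(x,r)}\vr(t).
\]

\begin{theorem}\label{morrey}
Every martingale solution satisfies
\[
\E_L\int_0^TM(t,r)^{5/3}\dt\lesssim r^{9/4}=\big(r^{27/20}\big)^{5/3},\qquad0<r\le1 .
\]
\end{theorem}

We treat separately a boundary layer of width about $\sqrt r$ and the rest of the domain.

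\subsection{The boundary layer}
Test functions built from the distance to the boundary are a known device in pressure estimates, cf.\ \cite{Ku}. Here it matters that the leading convective term has a sign.

\begin{lemma}\label{layer}
For all $h>0$ we have $\E_L\int_0^T\int_{Q\cap\{d<h\}}p\lesssim h^{1/2}$.
\end{lemma}

\begin{proof}
There are $h_0>0$ and $\mathbf N\in C^1(\Ov Q;\R^3)$ such that $\mathbf N=\nabla d$ in $Q\cap\{d<h_0\}$. By \eqref{b1} we may assume $h<h_0$. The field $\vp=\min\{d,h\}\mathbf N$ is Lipschitz and vanishes on $\partial Q$. It is a uniform limit of fields in $C^\infty_c(Q)$ whose gradients converge boundedly and a.e., so it is admissible in \eqref{mom}. We have
\[
|\vp|\le ch,\qquad\nabla\vp=\mathbf 1_{\{d<h\}}\nabla d\otimes\nabla d+O(h).
\]
Hence, on $\{K\le L\}$,
\[
\int_0^T\!\!\int_{Q\cap\{d<h\}}\big(p+\vr(\vu\cdot\nabla d)^2\big)\lesssim h+|\mathcal I(\vp)|+\int_0^T\!\!\int_{Q\cap\{d<h\}}|\bS| .
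\]
The trace theorem on the level sets of $d$ gives $\int_{Q\cap\{d<h\}}(1+\vt)^2\le ch\|1+\vt\|^2_{W^{1,2}}$. By \eqref{Spt} and \eqref{b2}, the last integral is $\lesssim h^{1/2}$. We conclude with \eqref{ito}.
\end{proof}

\subsection{A test function that spreads the mass}

\begin{lemma}\label{transport}
For $0<r\le1$ there is an adapted field $\vp$, a.s.\ Lipschitz in $(t,x)$ and zero where $d\le r$, such that
\begin{equation}\label{t1}
|\vp|\le c,\qquad\Div\vp\ge-c,\qquad
\int_Q\vr\vu\cdot(\partial_t\vp+\vu\cdot\nabla\vp)\ge-c\int_Q\vr|\vu|^2\quad\text{for a.a. }t .
\end{equation}
On $\{K\le L\}$ it satisfies $\|\nabla\vp\|_{L^\infty_tL^3_x}\lesssim1$ and, with a constant $C_L\ge3$ independent of $r$,
\begin{equation}\label{t2}
\int_{B(x,r)}\vr(t)\le c\,r^{21/10}\big(4+\Div\vp(t,x)\big)^3\qquad\text{whenever }d(x)\ge C_L\sqrt r .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: construction.} Let
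\[
\bL=r\mathbb Z^3,\qquad\bL_0=\{y\in\bL:d(y)>r\},\qquad\mathfrak m=r^{21/10}.
\]
We regard $\mathfrak m$ as the capacity of each site of the finite set $\bL_0$. For prices $w\in[0,\infty)^{\bL_0}$, extended by zero to $\bL$, define
\[
\mathcal Z(x)=\sum_{y\in\bL}e^{-|x-y|^2/(2r^2)-w_y},\qquad
\pi_y(x)=\frac{e^{-|x-y|^2/(2r^2)-w_y}}{\mathcal Z(x)},\qquad
\phi(x)=\frac{|x|^2}2+r^2\log\mathcal Z(x).
\]
Let $\Cov$ and $\Var$ refer to the probability measure $(\pi_y(x))_{y\in\bL}$. Differentiation gives
\[
\nabla\phi=\sum_y\pi_y\,y,\qquad\nabla^2\phi=r^{-2}\Cov(y,y)\ge0 .
\]
Put $\tilde\vr=\omega_{4r}*\vr$, and let $w(t)$ minimize
\[
\Psi_t(w)=\int_{\R^3}\tilde\vr(t)\log\mathcal Z\dx+\mathfrak m\sum_yw_y\qquad\text{over }[0,\infty)^{\bL_0}.
\]
Its derivatives are
\[
\partial_{w_y}\Psi_t=\mathfrak m-m_y,\quad\text{where }m_y=\int\tilde\vr\,\pi_y\dx,\qquad
\nabla_w^2\Psi_t[\xi,\xi]=\int\tilde\vr\Var(\xi)\dx .
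\]
Here $\xi$ is extended by zero outside $\bL_0$.

The function $\tilde\vr(t)$ has constant positive mass and is supported in a fixed compact set. On that set $|\log\mathcal Z|$ is bounded independently of $w$, because the sites outside $\bL_0$ have price zero. So minimizers exist and stay in a bounded set. On bounded sets of $w$ the Hessian is positive definite, uniformly in $t$. Indeed, $\Var(\xi)\ge\pi_{y_*}\sum_y\pi_y\xi_y^2$ for any fixed $y_*\notin\bL_0$. By the continuity equation, $\nabla_w\Psi_t$ is Lipschitz in $t$, uniformly in $w$. Hence $w(t)$ is unique, adapted and Lipschitz in $t$. We shall not need its Lipschitz constant.

From now on $w=w(t)$. The optimality conditions are
\begin{equation}\label{kkt}
m_y\le\mathfrak m\quad\text{for }y\in\bL_0,\qquad m_y=\mathfrak m\quad\text{if }w_y>0 .
\end{equation}
Now $\dot w_y=0$ a.e.\ on $\{w_y=0\}$, while $m_y$ is constant on the open set $\{w_y>0\}$. Therefore
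\begin{equation}\label{compl}
\dot w_y\,\dot m_y=0\qquad\text{for all }y\text{ and a.a. }t.
\end{equation}
We define
\[
\vv=\omega_{4r}*\nabla\phi-x,\qquad\chi=\min\{1,(d/r-1)_+\},\qquad\vp=\chi\vv .
\]

\emph{Step 2: size of the field.} Let $\bL_1=\{y:w_y>0\}$ and $D(x)=\dist(x,\bL\setminus\bL_1)$. Then $\mathcal Z\ge e^{-D^2/(2r^2)}$, so $\pi_y(x)\le e^{-3|x-y|^2/(8r^2)}$ when $|x-y|\ge2D(x)$. Consequently
\begin{equation}\label{second}
\sum_y\pi_y(x)|y-x|^2\le4D(x)^2+cr^2 .
\end{equation}
Thus $|\nabla\phi-x|\le c(D+r)$. Since $D$ is $1$-Lipschitz and $\vv=\omega_{4r}*(\nabla\phi-x)$,
\begin{equation}\label{vsize}
|\vv|+r|\nabla\vv|\le c(D+r).
\end{equation}
The definition of $\bL_0$ gives $D\le d+r$. Hence $|\vp|\le c$ and $|\vv||\nabla\chi|\le c$. As $\Div\vv\ge-3$ by convexity, we also get $\Div\vp\ge-c$.

Let $N=\#\bL_1$, and let $\pi_y^0$ be the weights for $w=0$. They are lattice translates of one function and sum to one, so $\int\pi_y^0=r^3$. Raising the prices on $\bL_1$ lowers the probability of $\bL_1$, so $\sum_{\bL_1}\pi_y\le\sum_{\bL_1}\pi^0_y\le1$. By \eqref{kkt} and H\"older's inequality,
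\[
N\mathfrak m=\int\tilde\vr\sum_{y\in\bL_1}\pi_y\le\|\vr(t)\|_{5/3}\,(Nr^3)^{2/5}.
\]
On $\{K\le L\}$ this gives $N\lesssim r^{-3/2}$. A ball of radius $cr(1+N^{1/3})$ contains more than $N$ sites, so
\begin{equation}\label{Dsize}
D\lesssim\sqrt r .
\end{equation}
Moreover, $D\le r$ outside the lattice cubes centred at $\bL_1$, whose total volume is $Nr^3\lesssim r^{3/2}$. By \eqref{vsize},
\[
\|\nabla\vp(t)\|_3\lesssim1+r^{-1/2}\big(r^{3/2}\big)^{1/3}\lesssim1 .
\]

\emph{Step 3: the inertial terms.} Fix $t$. In this step $\pi_y$, $\Cov$ and $\Var$ are evaluated at $x-z$, and $\langle\cdot\rangle$ denotes integration against $\vr(t,x)\omega_{4r}(z)\dx\dd z$. Put
\[
A_y=r^{-2}\,\vu(t,x)\cdot y,\qquad B_y=\dot w_y .
\]
For a fixed sequence $(f_y)$ of at most linear growth, differentiation of $\pi_y$ gives
\[
\sum_yf_y\,\big(\partial_t+\vu(t,x)\cdot\nabla\big)\pi_y=\Cov(f,A-B).
\]
By the continuity equation, $\dot m_y=\langle(\partial_t+\vu(t,x)\cdot\nabla)\pi_y\rangle$. Taking $f=B$ and using \eqref{compl}, we find
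\[
\langle\Cov(B,A-B)\rangle=0 .
\]
Taking $f=A$, we then obtain
\begin{align*}
\int_Q\chi\vr\vu\cdot(\partial_t+\vu\cdot\nabla)(\vv+x)
&=r^2\langle\chi\Cov(A,A-B)\rangle=r^2\langle\Cov(\chi A-B,A-B)\rangle\\
&=r^2\big\langle\Var(A-B)-(1-\chi)\Cov(A,A-B)\big\rangle\\
&\ge-\tfrac14r^2\big\langle(1-\chi)^2\Var(A)\big\rangle .
\end{align*}
If $\chi(x)<1$ and $|z|\le4r$, then $D(x-z)\le7r$, and \eqref{second} gives $r^2\Var(A)\le c|\vu(t,x)|^2$. The integral in \eqref{t1} differs from the one just estimated by
\[
-\int_Q\chi\vr|\vu|^2+\int_Q\vr(\vu\cdot\vv)(\vu\cdot\nabla\chi)\ge-c\int_Q\vr|\vu|^2 .
\]
This proves \eqref{t1}.

\emph{Step 4: the divergence detects the mass.} Let $K\le L$, and fix $t$ and $x_0$. Set
\[
G=3+\Div\vv(x_0)=(\omega_{4r}*\Delta\phi)(x_0)\ge0,\qquad\xi=\nabla\phi(x_0).
\]
Then $\int_{B(x_0,3r)}\Delta\phi\le cr^3G$. The function $\phi_0(x)=\phi(x)-\phi(x_0)-\xi\cdot(x-x_0)$ is convex and nonnegative, and it vanishes at $x_0$. On $\partial B(x_0,3r)$ it is therefore at most $3r$ times its normal derivative. By the divergence theorem, its integral over this sphere is at most $cr^4G$. Since $\phi_0$ is subharmonic, comparison with its Poisson integral gives $\phi_0\le c_1r^2G$ in $B(x_0,2r)$.

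For $x\in B(x_0,r)$ and $|z|=r$ it follows that
\[
\sum_y\pi_y(x)e^{z\cdot(y-\xi)/r^2}=e^{(\phi_0(x+z)-\phi_0(x))/r^2}\le e^{c_1G}.
\]
Let $\mathcal C$ be the cube with centre $\xi$ and half-side $(c_1G+3)r$. Markov's inequality with $z=\pm r\mathbf e_i$, $i=1,2,3$, shows that
\[
\sum_{y\in\mathcal C}\pi_y(x)\ge1-6e^{-3}\ge\tfrac12\qquad\text{for }x\in B(x_0,r).
\]
By \eqref{second}--\eqref{Dsize}, $|\xi-x_0|+rG\lesssim\sqrt r$. So if $d(x_0)\ge C_L\sqrt r$ with $C_L$ large, then $\mathcal C\cap\bL\subset\bL_0$, and $\chi=1$ near $x_0$. In that case \eqref{kkt} gives
\[
\int_{B(x_0,r)}\vr\le c\int_{B(x_0,r)}\tilde\vr\le c\sum_{y\in\mathcal C}m_y\le c\,\mathfrak m(1+G)^3 ,
\]
which is \eqref{t2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morrey}]
Insert the field of Lemma \ref{transport} in \eqref{testid}. By \eqref{t1}, \eqref{b1}, \eqref{ito} and the $L^1_tL^{3/2}_x$ bound on $\bS$,
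\[
\E_L\int_{Q_T}p\,(c+\Div\vp)\lesssim1 ,
\]
where $c\ge4$ is so large that the integrand is nonnegative. Let $B$ be a ball of radius $r/2$ and $\vr(B)=\int_B\vr(t)$. By H\"older's inequality, $\vr(B)^{5/3}\le cr^2\int_{B\cap Q}p$.

Suppose first that $d\ge C_L\sqrt r$ on $B$. Since $B\subset B(x,r)$ for all $x\in B$, \eqref{t2} gives
\[
\vr(B)^2\le c\,r^{2+7/10}\int_Qp\,(c+\Div\vp).
\]
In the opposite case,
\[
\vr(B)^{5/3}\le cr^2\int_{Q\cap\{d<2C_L\sqrt r\}}p .
\]
Neither right-hand side depends on $B$. H\"older's inequality and Lemma \ref{layer} now yield
\[
\E_L\int_0^TM(t,r/2)^{5/3}\dt\lesssim\big(r^{27/10}\big)^{5/6}+r^2r^{1/4}=2r^{9/4}.
\]
Finally, $M(t,r)\le cM(t,r/2)$ by covering.
\end{proof}

\subsection{Consequences for the velocity}
Define
\[
\mathcal N(t)=\sup_{0<r\le1}r^{-\frac43-\frac1{100}}M(t,r).
\]
Since $\frac43+\frac1{100}<\frac{27}{20}$, summation of Theorem \ref{morrey} over dyadic radii gives
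\begin{equation}\label{Nbound}
\E_L\int_0^T\mathcal N^{5/3}\dt\lesssim1 .
\end{equation}
For $0<\ep\le1$ put
\[
V_\ep(x)=\int_{|y|<\ep}\frac{1+\log(\ep/|y|)}{|y|^2}\,|\nabla\vu(x+y)|\dd y .
\]
We have $|\vu(x+z)-\vu(x)|\le|z|\int_0^1|\nabla\vu(x+\tau z)|\dd\tau$. The substitution $y=\tau z$ shows that, for a.a.\ $x$,
\begin{equation}\label{diff}
|\vu(x)-\vu^\ep(x)|\le c\int_{|z|<\ep}\frac{|\vu(x+z)-\vu(x)|}{|z|^3}\dd z\le cV_\ep(x).
\end{equation}
The next lemma is an elementary subcritical form of Adams' trace inequality \cite{Ad}.

\begin{lemma}\label{trace}
We have
\[
\int_{Q_T}\vr|\vu|V_\ep\le c\,\ep^{1/200}\,\|\mathcal N\|^{1/2}_{L^{5/3}(0,T)}\|\sqrt\vr\vu\|_{L^\infty_tL^2_x}\|\nabla\vu\|_{L^{3/2}_tL^{9/5}_x}.
\]
\end{lemma}

\begin{proof}
Fix $t$, let $f=|\nabla\vu(t)|$, and let $[f]_r(x)$ be the mean of $f$ over $B(x,r)$. Then $[f]_r\le cr^{-5/3}\|f\|_{9/5}$ and $[f]_r^{9/5}\le[f^{9/5}]_r$. By Fubini's theorem,
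\[
r^2\int\vr[f]_r^2\le cr^{5/3}\|f\|_{9/5}^{1/5}\int\vr\,[f^{9/5}]_r\le cr^{-4/3}M(t,r)\|f\|_{9/5}^2\le cr^{1/100}\mathcal N(t)\|f\|^2_{9/5}.
\]
With $r_l=2^{-l}\ep$ we have $V_\ep\le c\sum_{l\ge0}(1+l)r_l[f]_{r_l}$. Hence
\[
\|\sqrt\vr V_\ep\|_2\le c\ep^{1/200}\mathcal N(t)^{1/2}\|f\|_{9/5}.
\]
Apply the Cauchy--Schwarz inequality in $x$, and H\"older's inequality with exponents $3$ and $\frac32$ in $t$. The claim follows because $\frac32<\frac53$.
\end{proof}

\section{Pressure estimates}\label{sec:press}

This section concerns the approximate solutions. Their regularity $\vu\in L^2_tW^{1,2}_x$ serves only to justify a test function, and the corresponding norm never enters the estimates.

Let $T_1$ be smooth and concave, with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. For $k\in\mathbb N$ put
\[
T_k(z)=kT_1(z/k),\qquad G_k(z)=T_k(z)-zT_k'(z),\qquad\text{so that }0\le G_k\le2k\mathbf 1_{\{z>k\}} .
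\]
By \eqref{cont},
\begin{equation}\label{Tk}
\partial_tT_k(\vr)+\Div(T_k(\vr)\vu)=G_k(\vr)\Div\vu\qquad\text{in }(0,T)\times\R^3 .
\end{equation}
We use the small-scale part of the usual test function $\nabla\Delta^{-1}T_k(\vr)$ of \cite{Li,Fe}. Let $\Gamma=-1/(4\pi|x|)$ and $\Gamma_\ep=\Gamma-\omega_\ep*\Gamma$. By the mean value property $\Gamma_\ep$ vanishes for $|x|\ge\ep$, and $|\nabla^l\Gamma_\ep|\le c|x|^{-1-l}$ for $l=1,2$. The field $\Phi=\nabla\Gamma_\ep*T_k(\vr)$ satisfies
\begin{equation}\label{Phi}
|\Phi|\le ck\ep,\qquad\Div\Phi=T_k(\vr)-T_k(\vr)^\ep,\qquad\|\nabla\Phi\|_q\le c(q)\|\Div\Phi\|_q\quad(1<q<\infty),
\end{equation}
with norms over $\R^3$. For $\zeta\in C_c^1([0,T]\times Q)$ define
\[
J_\ep(k,\zeta)=\int_{Q_T}\zeta\,(p\Div\Phi-\bS:\nabla\Phi).
\]

\begin{lemma}\label{flux}
For $0<\ep\le1$ we have $\E_L|J_\ep(k,\zeta)|\lesssim k\ep^{1/200}\|\zeta\|_{C^1}$.
\end{lemma}

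\begin{proof}
By \eqref{Tk},
\[
\partial_t\Phi=-\nabla^2\Gamma_\ep*(T_k(\vr)\vu)+\nabla\Gamma_\ep*(G_k(\vr)\Div\vu)\in L^2_tL^6_x .
\]
So Lemma \ref{test}(b) applies to $\zeta\Phi$. In the material derivative the singular parts of $\nabla^2\Gamma_\ep$ cancel:
\[
(\partial_t\Phi+\vu\cdot\nabla\Phi)(x)=\int\nabla^2\Gamma_\ep(x-y)\big(\vu(x)-\vu(y)\big)T_k(\vr(y))\dd y+\nabla\Gamma_\ep*(G_k(\vr)\Div\vu)(x).
\]
By \eqref{diff} this is bounded by $ckV_\ep$. Lemma \ref{trace} and \eqref{Nbound} control its contribution to \eqref{testid}. All other terms apart from $J_\ep$ contain $\Phi$ without derivatives. By \eqref{Phi}, \eqref{b1}, \eqref{b4} and \eqref{ito}, they contribute $\lesssim k\ep\|\zeta\|_{C^1}$.
\end{proof}

\begin{lemma}\label{higher}
With $\gamma_*=\frac53+\frac1{2500}$ we have $\E_L\int_{Q_T}\vr^{\gamma_*}\lesssim1$.
\end{lemma}

\begin{proof}
For $0<h\le1$ take $\zeta\in C^1_c(Q)$ with $0\le\zeta\le1$, $\zeta=1$ on $\{d\ge h\}$ and $\|\zeta\|_{C^1}\le c/h$. The bound on the mass gives $T_k(\vr)^\ep\lesssim\ep^{-3}$ and $\|\nabla\Phi\|_4\le c\|T_k(\vr)\|_4\lesssim k^{3/4}$. Dividing $J_\ep(k,\zeta)$ by $k$ and using Lemmas \ref{layer} and \ref{flux}, we obtain
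\[
\E_L\int_{\{\vr\ge k\}}p\lesssim h^{1/2}+h^{-1}\ep^{1/200}+k^{-1}\ep^{-3}+k^{-1/4}.
\]
For $\ep=k^{-1/4}$ and $h=k^{-1/1200}$ the right-hand side is $\lesssim k^{-1/2400}$. Multiply by $k^{1/2500}$ and sum over dyadic $k$.
\end{proof}

Choose $\zeta_i\in C_c^\infty(Q_T)$, $i\in\mathbb N$, with $\|\zeta_i\|_{C^1}=1$ and with linear span dense in $C_0(Q_T)$. We collect our estimates in the random variable
\[
Y=\int_0^T\mathcal N^{5/3}+\int_{Q_T}\vr^{\gamma_*}+\|\vr\vu\|_{C^{1/4}([0,T];W^{-3,2})}+\sum_{i,k,l\ge1}2^{-i-k}|J_{2^{-l}}(k,\zeta_i)| .
\]
By \eqref{holder}, \eqref{Nbound} and the last two lemmas,
\begin{equation}\label{Y}
\E_LY\lesssim1\qquad\text{uniformly in }n .
\end{equation}

\section{The limit passage}\label{sec:limit}

Once $K$ and $Y$ are bounded, compactness is a deterministic matter.

\begin{proposition}\label{compact}
Let each $(\vr_j,\vt_j,\vu_j)$, $j\in\mathbb N$, be a path of one of the approximate solutions, satisfying {\rm(b), (c), (e)} of Definition \ref{def}. Suppose that $K\le L$ and $Y\le R$ for all these paths, and that their initial densities lie in a compact subset of $L^1(Q)$. Then, along a subsequence,
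\[
\vr_j\to\vr\ \text{ in }L^{5/3}(Q_T),\qquad\vt_j\to\vt\ \text{ in }L^4(Q_T),\qquad\sqrt{\vr_j}\vu_j\to\sqrt\vr\vu\ \text{ in }L^2(Q_T),
\]
where $\vu$ is the weak limit of $\vu_j$.
\end{proposition}

The proof occupies Sections \ref{ss:temp}--\ref{ss:kin}. The bounds \eqref{b1}--\eqref{b4} apply, since they were derived pathwise. Passing to a subsequence, we may assume the following:
\begin{itemize}
\item the initial densities converge in $L^1(Q)$ to some $\vr_0$;
\item $\vu_j\rightharpoonup\vu$ in the Sobolev spaces of \eqref{b3};
\item $(\vr_j,\vt_j)$ generates a Young measure, consisting by \eqref{b1} and \eqref{b2} of probability measures on $[0,\infty)\times(0,\infty)$;
\item the viscosities $\mu_j,\eta_j$ of the $j$-th path converge locally uniformly, the approximation index being constant or tending to infinity.
\end{itemize}
In this proof we denote the limit viscosities by $\mu,\eta$. A bar denotes a weak limit in $L^1(Q_T)$.

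\subsection{Strong convergence of the temperature}\label{ss:temp}
We follow \cite[Chapter 3]{FN}, and first recall a standard fact. Let $f_j$ be bounded in $L^q(Q_T)$, $q>1$. Suppose that $\partial_tf_j+\Div\mathbf g_j$ is locally bounded in measures, for some $\mathbf g_j$ bounded in $L^1$. If $v_j$ is bounded in $L^\infty(Q_T)\cap L^1_tW^{1,1}_x$, then
\begin{equation}\label{prod}
\Ov{fv}=\Ov f\,\Ov v .
\end{equation}
Indeed, for $\zeta\in C_c^\infty(Q_T)$ and small $\ep$ we have $\int\zeta f_jv_j=\int(\zeta f_j)^\ep v_j+O(\ep^{1-1/q})$, uniformly in $j$. For fixed $\ep$ the sequence $(\zeta f_j)^\ep$ is bounded in $BV(Q_T)$, hence compact in $L^1$.

Apply \eqref{prod} to $f_j=b(\vr_j)$ and $v_j=G(\vt_j)$, with $b\in C^1_c[0,\infty)$ and $G$ bounded and Lipschitz. It shows that the Young measure is a.e.\ a product $\nu_{t,x}\otimes\nu'_{t,x}$.

By \eqref{ent}, the distribution $\partial_t(\vr_js_j)+\Div(\vr_js_j\vu_j+\vq_j/\vt_j)$ is nonnegative. By \eqref{b4} it is therefore locally bounded in measures. Now \eqref{prod} with $f_j=\vr_js_j$ and $G(\theta)=\theta/(1+\theta)$ gives
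\[
\iiint\big((\vr s)(\xi,\theta)-(\vr s)(\xi,\theta')\big)\big(G(\theta)-G(\theta')\big)\dd\nu(\xi)\dd\nu'(\theta)\dd\nu'(\theta')=0\quad\text{a.e.}
\]
Since $a>0$, the function $\vr s$ is strictly increasing in the temperature, even at zero density. So $\nu'$ is a Dirac mass. Along a subsequence $\vt_j\to\vt>0$ a.e., and the convergence holds in $L^4(Q_T)$ by \eqref{b2}. Consequently
\begin{equation}\label{coef}
\mu_j(\vt_j)\to\mu(\vt),\qquad\lambda_j:=\tfrac43\mu_j(\vt_j)+\eta_j(\vt_j)\to\lambda\qquad\text{a.e. and in }L^4(Q_T).
\end{equation}

\subsection{The effective viscous flux}
Fix $k$ and write $z=\Ov{T_k(\vr)}$. By \eqref{Tk}, $T_k(\vr_j)\to z$ in $C_w([0,T];L^q(Q))$ for every $1<q<\infty$. Hence $\Ov{T_k(\vr)\vu}=z\vu$. Also, for fixed $\ep$, $T_k(\vr_j)^\ep\to z^\ep$ and $\Phi_j\to\Phi:=\nabla\Gamma_\ep*z$ uniformly.

As $\nabla\Phi_j$ is symmetric,
\[
\bS_j:\nabla\Phi_j=\lambda_j\Div\vu_j\Div\Phi_j+2\mu_j(\vt_j)\mathcal B(\vu_j,\Phi_j),
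\]
where
\[
\mathcal B(\vu,\Phi)=\nabla\vu:\nabla\Phi-\Div\vu\Div\Phi=\Div\big(\Phi\cdot\nabla\vu-\Phi\Div\vu\big).
\]
The second expression shows that $\mathcal B(\vu_j,\Phi_j)\to\mathcal B(\vu,\Phi)$ in distributions. The first shows that this sequence is bounded in $L^{3/2}(Q_T)$. The pressures are bounded in some $L^q(Q_T)$ with $q>1$, by $Y\le R$ and \eqref{b2}. Using \eqref{coef}, we see that $J_\ep(k,\zeta_i)$ converges, as $j\to\infty$, to
\[
J^\infty_\ep=\int_{Q_T}\zeta_i\Big[\Ov{pT_k(\vr)}-\Ov p\,z^\ep-\lambda\big(\Ov{T_k(\vr)\Div\vu}-z^\ep\Div\vu\big)-2\mu(\vt)\mathcal B(\vu,\Phi)\Big].
\]
Since $Y\le R$, Fatou's lemma gives $\sum_l|J^\infty_{2^{-l}}|<\infty$, so $J^\infty_{2^{-l}}\to0$. As $\ep\to0$, we have $z^\ep\to z$ and $\nabla\Phi\to0$ in every $L^q(Q_T)$, $q<\infty$. We arrive at Lions' identity
\begin{equation}\label{evf}
\Ov{pT_k(\vr)}-\Ov p\,z=\lambda\big(\Ov{T_k(\vr)\Div\vu}-z\Div\vu\big)\qquad\text{a.e. in }Q_T .
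\end{equation}

\subsection{Strong convergence of the density}\label{ss:dens}
We use a weighted form of the oscillation defect measure of \cite{Fe,FN},
\[
O_k=\int_{Q_T}\frac1\lambda\iint|T_k(\xi)-T_k(\xi')|^{8/3}\dd\nu(\xi)\dd\nu(\xi')<\infty ,
\]
and show directly that $O_k\to0$. The left-hand side of \eqref{evf} equals
\[
\frac12\iint\big(p(\xi,\vt)-p(\xi',\vt)\big)\big(T_k(\xi)-T_k(\xi')\big)\dd\nu(\xi)\dd\nu(\xi').
\]
By \eqref{pprop}, \eqref{coef} and Jensen's inequality,
\begin{equation}\label{osc}
\lim_j\int_{Q_T}\frac{|T_k(\vr_j)-z|^{8/3}}{\lambda_j}\le O_k\le c\int_{Q_T}\big(\Ov{T_k(\vr)\Div\vu}-z\Div\vu\big).
\end{equation}

The bounded function $z$ solves $\partial_tz+\Div(z\vu)=\Ov{G_k(\vr)\Div\vu}$ in $(0,T)\times\R^3$, with initial value $T_k(\vr_0)$. We recall the DiPerna--Lions lemma \cite{DL}. If $y$ is bounded, $\vu\in L^1_tW^{1,1}_x$ and $\partial_ty+\Div(y\vu)=f\in L^1$, then
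\[
\partial_tB(y)+\Div(B(y)\vu)+(yB'(y)-B(y))\Div\vu=B'(y)f\qquad\text{for }B\in C^1 .
\]
Initial values are included by extending $y$ constantly, and $\vu$ and $f$ by zero, to negative times.

Let $k\ge2$. We apply the lemma to $y=T_k(\vr_j)$ and to $y=z$, with
\[
B(y)=(y+\tfrac1k)\log(y+\tfrac1k),\qquad yB'(y)-B(y)=y-\tfrac1k\log(y+\tfrac1k).
\]
Test both equations with a nonincreasing $\psi\in C_c^\infty[0,T)$ such that $\psi(0)=1$, subtract, and let $j\to\infty$. The initial terms cancel. The term $-\int\psi'\,\big(\Ov{B(T_k(\vr))}-B(z)\big)$ is nonnegative by convexity. Dropping it and letting $\psi\uparrow1$, we get
\[
\int_{Q_T}\big(\Ov{T_k(\vr)\Div\vu}-z\Div\vu\big)\lesssim\frac{\log k}k+\limsup_j\int_{Q_T}\Big|\log\frac{T_k(\vr_j)+1/k}{z+1/k}\Big|\,G_k(\vr_j)|\Div\vu_j| .
\]
Where $G_k(\vr_j)\ne0$ we have $\vr_j>k$ and $k\le T_k(\vr_j)\le2k$. If $z\ge k/2$, the logarithm is at most $2|T_k(\vr_j)-z|/k$ in modulus. If $z<k/2$, it is at most $c\log k$, while $|T_k(\vr_j)-z|\ge k/2$. In both cases the integrand is bounded by
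\[
c\log k\,\frac{|T_k(\vr_j)-z|}{\lambda_j^{3/8}}\;\lambda_j^{3/8}|\Div\vu_j|\;\mathbf 1_{\{\vr_j>k\}} .
\]
We apply H\"older's inequality with $\frac38+\frac{10}{17}+\frac5{136}=1$. Since $\lambda_j^{3/8}\le c\lambda_j^{1/2}$ and $|\{\vr_j>k\}|\lesssim1/k$, \eqref{b3} and \eqref{osc} give
\[
O_k\lesssim k^{-1}\log k+k^{-5/136}(\log k)\,O_k^{3/8}.
\]
Thus $O_k\to0$. By Fatou's lemma $\iint|\xi-\xi'|^{8/3}\dd\nu\dd\nu=0$ a.e., so $\nu$ is a Dirac mass. Hence $\vr_j\to\vr$ in measure. Since $\gamma_*>\frac53$, the convergence holds in $L^{5/3}(Q_T)$.

\subsection{Convergence of the kinetic energy}\label{ss:kin}
We now know that $\sqrt{\vr_j}\vu_j\rightharpoonup\sqrt\vr\vu$ in $L^2(Q_T)$. By $Y\le R$ and \eqref{b1}, also $\vr_j\vu_j\to\vr\vu$ in $C_w([0,T];L^{5/4}(Q))$. So $(\vr_j\vu_j)^\ep\to(\vr\vu)^\ep$ uniformly. By \eqref{diff} and Lemma \ref{trace},
\[
\int_{Q_T}\vr_j|\vu_j|^2=\int_{Q_T}(\vr_j\vu_j)^\ep\cdot\vu_j+O(\ep^{1/200})\qquad\text{uniformly in }j .
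\]
The same formula holds for $(\vr,\vu)$. Indeed, along a subsequence $\vr_j(t)\to\vr(t)$ in $L^1(Q)$ for a.a.\ $t$, whence $\mathcal N\le\liminf_j\mathcal N_j$ a.e. Letting $j\to\infty$ and then $\ep\to0$, we obtain $\|\sqrt{\vr_j}\vu_j\|_2\to\|\sqrt\vr\vu\|_2$. This proves Proposition \ref{compact}.\qed

\subsection{Stochastic compactness}
We return to the approximate solutions $(\vr_n,\vt_n,\vu_n)$. Their extended data $\mathbf d_n$ converge in law, so they are tight. By \eqref{Ebound}, the variables $K_n$ are bounded in probability. By \eqref{Y},
\[
\mathbb P(Y_n>R)\le\mathbb P(K_n>L)+c(L)/R ,
\]
so the same holds for $Y_n$. Proposition \ref{compact} and Lemma \ref{bounds} now show that the laws of
\[
\big(\mathbf d_n,\ \vr_n,\ \vt_n,\ \sqrt{\vr_n}\vu_n,\ \vu_n,\ \vr_n\vu_n,\ W^n,\ K_n\big)
\]
are tight on the Polish space
\[
\mathcal X_0\times L^{5/3}(Q_T)\times L^4(Q_T)\times L^2(Q_T)\times W^{-1,2}(Q_T)\times C([0,T];W^{-4,2}(Q))\times C([0,T];\mathfrak U_0)\times\R .
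\]
By the theorems of Prokhorov and Skorokhod, we may pass to a subsequence and to a new probability space on which these variables converge a.s. We keep the notation.

Two standard facts will be used.
\begin{enumerate}[label={\rm(\roman*)}]
\item A tuple consisting of data, fields and noise that has the same joint law as a martingale solution is itself a martingale solution, for the augmented filtration generated by its data and its past \cite[Theorem 2.9.1]{BFH}.
\item Let $W^n$ and $W$ be Wiener processes, and let $G^n$ and $G$ be progressively measurable for the respective filtrations. Suppose that $W^n\to W$ in $C([0,T];\mathfrak U_0)$ and $G^n\to G$ in $L^2(0,T;\ell^2)$, in probability. Then $\int_0^\cdot G^n\dd W^n\to\int_0^\cdot G\dd W$ in $L^2(0,T)$ in probability; see \cite[Lemma 2.1]{DGT} and \cite[Lemma 2.6.6]{BFH}.
\end{enumerate}

By (i), the new variables solve the approximate problems. Since $\sup_nK_n<\infty$ a.s., the bounds \eqref{b1}--\eqref{b4} hold on almost every path, uniformly in $n$. Let $\mathbf d,\vr,\vt,\vu,W$ denote the limits. Then $\vu_n\rightharpoonup\vu$ in $L^2_tW^{1,8/5}_x$, the limits of $\sqrt{\vr_n}\vu_n$ and $\vr_n\vu_n$ are $\sqrt\vr\vu$ and $\vr\vu$, and $\vt>0$ by the bound on $\log\vt_n$. By Section \ref{ss:approx}, $\mathbf d$ is the extension of a datum with law $\Lambda$.

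Let $(\mathfrak F_t)$ be the augmented filtration generated by $\mathbf d$ and the past of $(\vr,\vt,\vu,W)$. For every $n$, the increments of $W^n$ after time $t$ are independent of $\mathbf d_n$ and of $(\vr_n,\vt_n,\vu_n,W^n)$ restricted to $(0,t)$. Independence is preserved under a.s.\ convergence. So $W$ is an $(\mathfrak F_t)$-Wiener process, and (a) of Definition \ref{def} holds.

\subsection{The limit in the equations}
We argue first on a fixed path. We may extract a.e.\ convergent subsequences, because the limits are already identified. By \eqref{pprop} and Vitali's theorem,
\begin{equation}\label{L1}
p_n\to p,\qquad\mathcal E_n\to\mathcal E,\qquad\vr_n\vu_n\otimes\vu_n\to\vr\vu\otimes\vu\qquad\text{in }L^1(Q_T).
\end{equation}
Suppose that $a_n\to a$ a.e., that $v_n\rightharpoonup v$ in $L^1$, and that $a_nv_n$ is bounded in $L^q$ with $q>1$. Then $a_nv_n\rightharpoonup av$ in $L^q$, by Egorov's theorem. Together with \eqref{b2}--\eqref{b4}, this identifies the weak limits of $\bS_n$, $\vr_ns_n$, $\vr_ns_n\vu_n$, $\vq_n/\vt_n$ and of all terms in \eqref{cont}. It also identifies the weak $L^2$ limits of
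\[
\sqrt{\mu_n(\vt_n)/\vt_n}\;\mathbb D\vu_n,\qquad\sqrt{\eta_n(\vt_n)/\vt_n}\,\Div\vu_n,\qquad\sqrt{\kappa_n(\vt_n)}\,\nabla\log\vt_n .
\]
Hence $\int\psi\sigma\le\liminf\int\psi\sigma_n$ for bounded $\psi\ge0$. Fatou's lemma handles $\vr_nH_n/\vt_n$. This proves (b), (c) and (e).

It remains to treat the noise. We claim that
\[
\sqrt{\vr_n}\,\vF^n_k(x,\vr_n,\vt_n,\vu_n)\to\sqrt\vr\,\vF_k(x,\vr,\vt,\vu)\qquad\text{in }L^2(Q_T;\ell^2).
\]
On $\{\vr>0\}$ we have $\vu_n\to\vu$ a.e., so each component converges a.e. On $\{\vr=0\}$ each component tends to zero a.e.\ by \eqref{noise}, because $\sqrt{\vr_n}\vu_n\to0$ there. The claim follows from \eqref{noise2}, \eqref{L1} and Vitali's theorem.

Thus the It\^o correction in \eqref{en} converges. The stochastic integrands
\[
\int_Q\vr_n\vF_k^n\cdot\vp,\qquad\int_Q\vr_n\vF^n_k\cdot\vu_n
\]
converge in $L^1(0,T)$ for each $k$. They are bounded by $f_k$ times a constant depending only on the path and on $\vp$. So they converge in $L^2(0,T;\ell^2)$ a.s. By (ii) and \eqref{L1}, the limit satisfies \eqref{mom} and \eqref{en} for a.a.\ $\tau$. Both sides of \eqref{mom} are continuous in $\tau$ with values in $W^{-4,2}(Q)$, so it holds for all $\tau$ and $\vp$. This gives (d) and (f), and completes the proof of Theorem \ref{main}.\qed

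\section{Conclusion and remaining restrictions}

Theorem \ref{main} covers every power law between constant and linear viscosity. Some restrictions remain.

The concavity of $g$ is needed only for the weighted bound on $\Div\vu$ in \eqref{b3}, which enters in Section \ref{ss:dens}. The other velocity bounds follow from the unweighted Korn inequality once $\mu$ is bounded below. We do not know whether the theorem holds for a viscosity that oscillates arbitrarily between a constant and a linear function.

We have also kept both effects of radiation. The condition $a>0$ gives compactness of the temperature on the vacuum set. The cubic growth of $\kappa$ gives $\vt\in L^3_tL^9_x$, and hence the exponent $\frac95$ in \eqref{b3}. If both $\mu$ and $\kappa$ were bounded, Lemma \ref{trace} would require a Morrey exponent above $\frac74$, which our estimate does not reach. Finally, as in \cite{BF}, the solutions are weak in the probabilistic sense, and we make no claim about pathwise solutions.

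\end{document}
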